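\documentclass{scrartcl}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{alphThm}{Theorem}
\renewcommand{\thealphThm}{\Alph{alphThm}}
\newtheorem{alphCor}[alphThm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[subsubsection]{Definition}
\newtheorem{cons}[subsubsection]{Construction}
\newtheorem{nota}[subsubsection]{Notation}
\newtheorem{recollect}[subsubsection]{Recollections}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\sP}{\mathcal{P}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sH}{\mathcal{H}}
\newcommand{\sL}{\mathcal{L}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Qd}{\mathrm{Qd}}
\DeclareMathOperator{\fib}{fib}
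\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\ind}{Ind}
\DeclareMathOperator*{\colim}{colim}

\title{Equivariant fundamental classes and smooth free actions on products of two spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a finite group of rank two acts freely and smoothly on a product of two spheres, provided that it does not $p'$--involve $\Qd(p)$ for any odd prime $p$. Adem--Smith and Jackson had constructed actions of these groups on finite complexes, and our result answers for all of them the question of Adem--Davis whether the complex can be replaced by an actual product of spheres. In particular, Milnor's condition on dihedral subgroups has no counterpart for these groups. The proof applies the localisation principle behind the gluing classes of Hilman--Kirstein--Kremer to the quadratic structure of a surgery problem.
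\end{abstract}

\tableofcontents

\section{Introduction}

The finite groups which act freely on a sphere were determined in two stages. Swan \cite{Swa60} showed that $G$ acts freely on a finite complex homotopy equivalent to a sphere as soon as it has no subgroup $C_p\times C_p$. For manifolds there is a further obstruction, due to Milnor \cite{Mil57}: a dihedral group of order $2p$ cannot act freely on any sphere. Madsen--Thomas--Wall \cite{MTW76} then proved by surgery that there are no others.

The same two stages appear for products of spheres. Recall that the \textit{rank} of $G$ is the largest $r$ such that $C_p^r\leq G$ for some prime $p$. Benson--Carlson \cite{BC87} conjectured that a group of rank $r$ acts freely on a finite complex homotopy equivalent to a product of $r$ spheres. For $r>1$, Adem--Davis \cite{AD02} asked further whether a group with such an action acts freely on an actual product of $r$ spheres.

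In rank two, the first stage was carried out by Adem--Smith \cite{AS01} and Jackson \cite{Jac07} for all groups outside one explicit class. The second stage has been completed only for special families, such as $p$--groups. The goal of this article is to complete it for every group covered by their theorem.

\vspace{1mm}
\noindent\textbf{Notations and conventions:} Throughout, $G$ is a finite group. We put $\Gamma=G\times C_2$, write $s$ for the generator of $C_2$, and write $\sigma$ for its real sign representation. A $G$--space is regarded as a $\Gamma$--space on which $s$ acts trivially. It is \textit{finite--dimensional} if it is $G$--homotopy equivalent to a finite--dimensional $G$--CW complex. We write $C(X)$ for the integral chains on $X$. Cohomology is integral unless stated otherwise. Finally, $\F$ is the family of subgroups of $G$ of prime power order and rank at most one. Each nontrivial member of $\F$ has a unique subgroup of prime order.

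\subsection*{Free actions in rank two}

Let $\Qd(p)=(C_p\times C_p)\rtimes \mathrm{SL}_2(p)$. One says that $G$ \textit{$p'$--involves} $\Qd(p)$ if $\Qd(p)$ embeds in $N_G(K)/K$ for some subgroup $K$ of order prime to $p$.

\begin{alphThm}\label{thmA}
Let $G$ be a finite group of rank two which does not $p'$--involve $\Qd(p)$ for any odd prime $p$. Then there is an odd number $n$ such that, for infinitely many odd numbers $m$, the group $G$ acts freely and smoothly on the standard $S^n\times S^m$. The action is trivial on homology.
\end{alphThm}

Since $\Qd(p)$ has even order and a nonabelian Sylow $p$--subgroup, we obtain the following.

\begin{alphCor}
A finite group of rank two acts freely and smoothly on a product of two spheres if it has odd order, or if its Sylow subgroups at odd primes are abelian. This includes $S_5$, $A_7$, $M_{11}$, $\mathrm{PSU}_3(4)$, and the groups $\mathrm{PSL}_2(p)$ and $\mathrm{PSL}_2(p^2)$ for all odd primes $p$.
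\end{alphCor}

The hypothesis of Theorem~\ref{thmA} is exactly that of Jackson's theorem. We say nothing about groups which involve $\Qd(p)$: our construction begins with a spherical fibration of a kind that does not exist for $\Qd(p)$ \cite{OY18}. We also make no attempt to keep $n$ and $m$ small.

\subsection*{Fundamental classes and isotropy separation}

Hilman--Kirstein--Kremer \cite{HKK24} treat the fundamental class of a Poincar\'e space with a group action as an equivariant class, which can be composed along fibrations and separated according to isotropy. Their gluing class \cite[\S4.5]{HKK24} rests on the fact that a Tate construction does not see the nonsingular part of a space. After applying one, the fundamental class is therefore carried by the singular part. They use this to obstruct actions. We apply it to the double point class of a normal map, and use it to construct actions.

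We first build a free $G$--space $X\simeq S^n\times S^m$ as a sphere bundle over a $G$--space $Y\simeq S^n$ with isotropy in $\F$. Restricted to any Sylow subgroup, $X$ is equivalent to a smooth manifold. A signed sum of these manifolds gives a degree one normal map to $X/G$. Its kernel is $C(X)\otimes\Lambda$ for a $G$--lattice $\Lambda$, and its quadratic structure is obtained from a class on $C(Y)\otimes\Lambda$ by multiplying with the fundamental class of the fibre.

If the class on $C(Y)\otimes\Lambda$ were itself quadratic, then half of the fibre sphere would provide a nullcobordism once $m+1$ is sufficiently divisible. Its failure to be quadratic is measured by a Tate construction, and so is carried by the fixed sets in $Y$ of the involutions of $G$. When these lie below the middle dimension, one algebraic surgery removes the failure. This gives the following criterion.

\begin{alphThm}[Theorem~\ref{thm:main}]\label{thmC}
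Suppose that each Sylow subgroup of $G$ has a nonzero complex character which is constant on $G$--conjugacy classes and has no trivial summand on any subgroup $C_p\times C_p$. Suppose that the character of the Sylow $2$--subgroup is negative on every involution. Then $G$ acts freely and smoothly on a product of two spheres.
\end{alphThm}

We show that the condition on involutions can be met unless $G$ has a central involution. In the remaining case, half of the \textit{base} sphere provides the nullcobordism. At no point do we need to compute a surgery obstruction group of $G$.

\subsection*{Relations to other work}

Smooth free actions of rank two $p$--groups on products of two spheres were constructed by Adem--Davis--\"Unl\"u \cite{ADU04} for $p\geq5$ and by \"Unl\"u--Yal\c{c}\i n \cite{UY12} for all $p$. Their methods apply to some other groups, but start from a suitable linear or smooth action of $G$ on a sphere. Whether such an action exists is a separate problem, for which see \cite{HY26}. Hambleton \cite{Ham06} treated products of two groups of rank one, on products of spheres of equal dimension. He thereby showed that dihedral subgroups need not be an obstruction. All groups in the two families just named satisfy the hypothesis of Theorem~\ref{thmA}.

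The idea of building $Y$ over a contractible complex with prime power isotropy is due to Hambleton--Yal\c{c}\i n \cite{HY17}, who used spherical fibrations. We need vector bundles, and prove for this purpose a variant of a result of L\"uck--Oliver \cite{LO01}. Normal maps obtained from virtual $G$--sets go back to Dress \cite{Dre75}. That the fixed sets of involutions interfere with quadratic structures is familiar in equivariant surgery, see for instance \cite{BM96}. The description of $C(X)$ as a tensor product is in the spirit of \cite{BC87}, and we remove finiteness obstructions by taking multiples as in \cite{Swa60}.

\subsection*{Organisation of the paper}

In \S\ref{sec:prelim} we recall the algebraic theory of surgery and provide the vector bundles and characters that we need. In \S\ref{sec:problem} we construct the surgery problem and identify its kernel. In \S\ref{sec:vanishing} we show that the obstruction vanishes and deduce Theorems~\ref{thmA} and~\ref{thmC}.

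\section{Preliminaries}\label{sec:prelim}

The three subsections below are independent of each other. The hypothesis on $\Qd(p)$ enters only in \S\ref{sec:characters}.

\subsection{Complexes and quadratic structures}

We work in the derived $\infty$--category $\D(\Z G)=\mathrm{Fun}(BG,\D(\Z))$. Tensor products and duals $K^\vee$ are taken over $\Z$. We regard $K^{\otimes2}$ as an object of $\D(\Z\Gamma)$, with $s$ exchanging the factors.

\begin{recollect}[Nilpotent objects]\label{rec:nilpotent}
Call an object \textit{nilpotent} if it lies in the thick subcategory generated by objects induced from the trivial subgroup. Nilpotent objects form a tensor ideal, which contains the chains on any finite--dimensional free $G$--space. For nilpotent $M$ the norm $M_{hG}\to M^{hG}$ is an equivalence. The same holds for spectra with $G$--action. A nilpotent complex with finitely generated total homology is perfect over $\Z G$.
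\end{recollect}

\begin{nota}
Let $\sC\subset\D(\Z G)$ consist of the complexes which have finitely generated total homology and lie in the thick subcategory generated by objects induced from members of $\F$. This is a stable subcategory. It contains the perfect complexes, and it is closed under duals and under tensoring with $G$--lattices.
\end{nota}

\begin{recollect}[Surgery obstructions, \cite{Ran80,Wal70}]
A $d$--dimensional \textit{quadratic structure} on a perfect complex $K$ is a class $\psi\in\pi_d(K^{\otimes2})_{h\Gamma}$. Its \textit{underlying class} is its transfer to $\pi_dK^{\otimes2}$, and $\psi$ is \textit{Poincar\'e} if this class is a duality. A \textit{nullcobordism} is a map $g\colon K\to L$ of perfect complexes together with a nullhomotopy of $g_*\psi$, such that the resulting class in $\pi_d(L\otimes\fib g)$ is a duality. Cobordisms are defined likewise. Both duality conditions may be checked after forgetting all group actions.

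The group $L_d^h(\Z G)$ is the cobordism group formed from complexes whose class in the finite group $\widetilde K_0(\Z G)$ is zero. A degree one normal map to a finite oriented Poincar\'e complex of dimension $d\geq5$ with fundamental group $G$ is normally cobordant to a homotopy equivalence if its quadratic kernel vanishes in $L^h_d(\Z G)$.
\end{recollect}

\begin{recollect}[Algebraic surgery]\label{rec:surgery}
We need Ranicki's algebraic surgery in the generality of \cite[\S2.4]{CDH}, which we state covariantly. Let $\Q$ be a quadratic functor from $\sC$ to spectra with cross effect $(K\otimes K')^{hG}$, and let $\psi\in\pi_n\Q(K)$ induce an equivalence $K^\vee[n]\simeq K$. Given $u\colon F\to K$, put $T=F^\vee[n]$ and $\overline K=\cofib(u)$, and let $g\colon K\simeq K^\vee[n]\to T$ be dual to $u$.

A nullhomotopy $h$ of $g_*\psi$ determines a nullhomotopy of $gu$, and hence a map $\overline g\colon\overline K\to T$. Then $K'=\fib(\overline g)$ carries a Poincar\'e structure $\psi'\in\pi_n\Q(K')$, whose image in $\fib(\Q(\overline K)\to\Q(T))$ is the pair consisting of the image of $\psi$ and of $h$. Moreover, $K\to\overline K\leftarrow K'$ is a Poincar\'e cobordism from $\psi$ to $\psi'$.
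\end{recollect}

\subsection{Vector bundles with prescribed fibres}

\begin{prop}\label{prop:bundles}
Let $A$ be a finite--dimensional $G$--CW complex with isotropy in a family $\sP$. Let $\chi$ be a conjugation invariant function on $\bigcup_{H\in\sP}H$ which restricts to a complex character of each $H\in\sP$. Then for some $r\geq1$ there is a complex $G$--vector bundle over $A$ whose fibre at each $a$ has character $r\chi|_{G_a}$.
\end{prop}

\begin{proof}
The universal space $E\sP$ has a semisimplicial model with $q$--simplices $O^{q+1}$, where $O=\coprod_{H\in\sP}G/H$. Since $A$ maps to a skeleton, it suffices to construct the bundle over each skeleton, allowing $r$ to grow. This is clear over the $1$--skeleton. We continue by equivariant obstruction theory.

Let $R_\chi(H)\subset R(H)$ be spanned by the irreducible constituents of $\chi|_H$. These groups form a coefficient system under restriction and conjugation. The automorphism group of the representation with character $r\chi|_H$ is a product of unitary groups, one for each constituent. For $r$ large compared with $q$, the $q$th homotopy group of its classifying space is thus zero for $q$ odd and $R_\chi(H)$ for $q=2i$. In the latter case an $H$--bundle $\zeta$ over $S^{2i}$ corresponds to $\sum_\rho\langle\mathrm{ch}_i\,\mathrm{Hom}_H(\rho,\zeta),[S^{2i}]\rangle\rho$.

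Suppose that $\zeta$ is defined over the $2i$--skeleton. Classify it by a $G$--map to a Grassmannian which is smooth on each simplex, and pull back an invariant connection. For a $2i$--simplex $\Delta$ with stabiliser $H$, use the Chern character forms to define
\[
b(\Delta)=\sum_\rho\Big(\int_\Delta\mathrm{ch}_i\,\mathrm{Hom}_H(\rho,\zeta)\Big)\rho\ \in\ R_\chi(H)\otimes\R .
\]
This formula is compatible with restriction to subgroups of $H$. Hence $b$ is a Bredon cochain whose coboundary is the obstruction cocycle. The obstruction class lies in the finitely generated group $H^{2i+1}_G(E\sP;R_\chi)$ and vanishes with real coefficients, so it has finite order $l$. The obstruction class of $\zeta^{\oplus l}$ is therefore zero, and this bundle extends over the next skeleton after a modification on the $2i$--cells.
\end{proof}

\subsection{Effective characters}\label{sec:characters}

A nonzero complex character of a Sylow $p$--subgroup of $G$ is called \textit{effective} if it is constant on $G$--conjugacy classes and has no trivial summand on any subgroup $C_p\times C_p$.

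\begin{thm}[Jackson \cite{Jac07}]\label{thm:jackson}
If $G$ has rank two and does not $p'$--involve $\Qd(p)$ for any odd prime $p$, then every Sylow subgroup of $G$ of rank two has an effective character.
\end{thm}

For a nontrivial $S\in\F$, let $\phi_S$ be the character induced from the reduced regular representation of its subgroup of prime order. It depends only on the orders of elements, and $S$ acts freely on the corresponding sphere. In particular, Sylow subgroups of rank one have effective characters too. We need more control at the prime $2$.

\begin{lem}\label{lem:two}
Let $G$ be as in Theorem~\ref{thm:jackson}, of even order, with Sylow $2$--subgroup $P$. Then $P$ has an effective character which is negative on all involutions, or $G$ has a central involution.
\end{lem}

\begin{proof}
If $P$ has rank one, take $\phi_P$. If the centre of $P$ contains a four--group, then this group contains every involution of $P$, and we induce its reduced regular representation.

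So assume that $P$ has rank two and a unique central involution $z$. Let $t\neq z$ be an involution of $P$. The four--group $\langle z,t\rangle$ contains all involutions of the proper subgroup $C_P(t)$. Hence any element of $N_P(C_P(t))\setminus C_P(t)$ conjugates $t$ to $zt$. An effective character $\chi$ therefore satisfies
\[
\chi(1)+\chi(z)+2\chi(t)=0 .
\]
If $z$ is conjugate in $G$ to some such $t$, it follows that $\chi$ equals $-\chi(1)/3$ on all involutions, and we are done by Theorem~\ref{thm:jackson}.

Otherwise, Glauberman's $Z^*$--theorem \cite{Gla66} says that $z$ is central modulo the largest normal subgroup $O$ of odd order. If $z$ centralises $O$, then it is the only involution of the normal subgroup $O\times\langle z\rangle$, and so it is central in $G$.

Suppose it does not. The group $O$ is generated by its $P$--invariant Sylow subgroups, so $z$ acts nontrivially on one of them, say on the $q$--group $Q$. By \cite[Thm.~5.3.13]{Gor68}, $z$ acts nontrivially on a characteristic subgroup $R\leq Q$ of exponent $q$, and hence on the Frattini quotient of $R$. A group of exponent $q$ and rank at most two is generated by two elements. We obtain a homomorphism $N_G(Q)\to\mathrm{GL}_2(q)$, which is injective on $P$ because it is nontrivial on $z$. Every four--group in $\mathrm{GL}_2(q)$ contains $-1$. Thus $z$ maps to $-1$, and all other involutions of $P$ have determinant $-1$.

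Let $\lambda\colon N_G(Q)\to\mathbb{C}^\times$ be the $2$--primary part of the determinant. By the Frattini argument $G=O\,N_G(Q)$, so $\lambda$ extends to a character of $G/O$. Now $\ind_{\langle z\rangle}^P(\mathrm{sign})+\lambda|_P$ is constant on $G$--conjugacy classes. It is effective because every four--group in $P$ has the form $\langle z,t\rangle$. Its value is $1-|P|/2$ at $z$ and $-1$ at the other involutions.
\end{proof}

\begin{defn}
An \textit{admissible character} for $G$ consists of a central subgroup $Z$ of order at most two and a function $\chi$ as in Proposition~\ref{prop:bundles}, where $\sP$ is the family of subgroups whose image in $G/Z$ has prime power order. We require that $\chi(1)>0$, that $\chi$ has no trivial summand on any $C_p\times C_p$, and that one of the following holds.
\begin{enumerate}
\item \textit{The gap case:} $Z=1$ and $\chi(t)<0$ for every involution $t$.
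\item \textit{The central case:} $Z=\langle z\rangle$ has order two, $\chi(z)=-\chi(1)$, and $\chi$ vanishes on all $2$--elements outside $Z$.
\end{enumerate}
\end{defn}

\begin{prop}\label{prop:admissible}
The groups in Theorems~\ref{thmA} and~\ref{thmC} have admissible characters.
\end{prop}

\begin{proof}
Effective characters of the Sylow subgroups, scaled to have the same degree, define a function $\chi$ on the elements of prime power order. This gives the gap case under the hypothesis of Theorem~\ref{thmC}. By Lemma~\ref{lem:two}, it remains to treat the groups in Theorem~\ref{thmA} with a central involution $z$. Here we use $\ind_{\langle z\rangle}^P(\mathrm{sign})$ at the prime $2$, which is effective since every four--group contains $z$. For $g$ of odd prime power order we put $\chi(zg)=-\chi(g)$.
\end{proof}

\section{The surgery problem}\label{sec:problem}

From now on, $G$ is a finite group with an admissible character $(Z,\chi)$. We construct a finite Poincar\'e complex with fundamental group $G$ in \S\ref{sec:stage} and a normal map to it in \S\ref{sec:normal}. In \S\ref{sec:kernel} we express the quadratic kernel through a fundamental class.

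\subsection{The two spheres}\label{sec:stage}

\begin{cons}[The base sphere]
By Leary--Nucinkis \cite{LN10}, every finite group acts on a finite--dimensional contractible complex with isotropy of prime power order. Applying this to $G/Z$ gives such a $G$--complex $B$ with isotropy in $\sP$. Proposition~\ref{prop:bundles} provides a bundle $\V_0$ over $B$ realising a multiple of $\chi$. We put
\[
\V=\V_0\oplus\V_0,\qquad Y=S(\V),
\]
and let $n+1$ be the real rank of $\V$. Then $Y\simeq S^n$ with $n\geq3$ odd, and $G$ preserves the orientation. The isotropy groups of $Y$ meet $Z$ trivially and contain no $C_p\times C_p$, so they lie in $\F$. Since $Y$ is finite--dimensional, we have $C(Y)\in\sC$.
\end{cons}

Let $U_j$ be the $j$--skeleton of a model for $E\F$ with finite skeleta. We fix a $G$--map $Y\to U_{j_0}$ with $j_0>n$. For $\mu\in H^k(G)$, we write $\fib(\mu)$ for the fibre of $\mu\colon\Z\to\Z[k]$ in $\D(\Z G)$.

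\begin{lem}[The fibre sphere]\label{lem:fibre}
For every $j\geq j_0$ there are a complex $G$--vector bundle $\eta$ over $U_j$, of real rank $k>0$, and a class $\mu\in H^k(G)$ such that:
\begin{enumerate}
\item $G$ acts freely on $S(\eta)$;
\item the Euler class $e(\eta)\in H^k((U_j)_{hG})$ is the pullback of $\mu$;
\item for every $K\in\sC$, the complex $K\otimes\fib(\mu)$ is perfect with trivial class in $\widetilde K_0(\Z G)$.
\end{enumerate}
The same then holds for $(\eta^{\oplus r},\mu^r)$ for every $r\geq1$.
\end{lem}

\begin{proof}
Take $N$ sufficiently divisible. Consider the function with value $N$ at the identity, $-N/(p-1)$ at elements of prime order $p$, and $0$ elsewhere. It restricts to a multiple of $\phi_S$ on each nontrivial $S\in\F$, so Proposition~\ref{prop:bundles} gives a bundle $\eta_0$ satisfying (1).

For such $S$, the ring $\widehat H^*(S)$ is periodic and $\widehat H^0(S)=\Z/|S|$ is local. Hence a class of even degree is a unit if it is nonzero on the subgroup of prime order, and is nilpotent otherwise.

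The total Chern class of the regular representation of $G$ restricts to $(1-x^{p-1})^{|G|/p}$ on each subgroup of order $p$. So for each $p$, one Chern class of positive degree is nonzero on all these subgroups. Adding suitable powers of the $p$--primary parts of these classes gives a homogeneous class $\mu_0\in H^*(G)$ which is a unit in $\widehat H^*(S)$ for all $S\in\F$.

Both $e(\eta_0)$ and $\mu_0$ are thus units on each orbit, and hence in the equivariant Tate cohomology ring of the finite complex $U_j$. This ring is finite in each degree and agrees with $H^*((U_j)_{hG})$ above degree $j$. Therefore $e(\eta_0)^a$ is the pullback of $\mu_0^b$ for some $a,b\geq1$. This gives a pair $(\eta_1,\mu_1)$ satisfying (1) and (2).

The complex $\fib(\mu_1)$ is perfect over each $S\in\F$. For $K\in\sC$, it follows that $K\otimes\fib(\mu_1)$ is nilpotent, and so perfect. Finally, $\fib(\mu_1^r)$ has a filtration whose quotients are $r$ even shifts of $\fib(\mu_1)$. Hence (3) holds for $\mu_1^r$ whenever $|\widetilde K_0(\Z G)|$ divides $r$.
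\end{proof}

\begin{cons}[The total space]\label{cons:X}
Given $j$ and $(\eta,\mu)$ as in Lemma~\ref{lem:fibre}, let $\xi$ be the pullback of $\eta\oplus\eta$ to $Y$. We put
\[
X=S(\xi),\qquad m=2k-1,\qquad d=n+m,\qquad E=\fib(\mu^2),\qquad E'=\fib(\mu)[k].
\]
The values of $j$ and $k$ will be fixed in \S\ref{sec:vanishing}. The space $X$ is a finite--dimensional free $G$--space. Since $U_j$ is $n$--connected, $\xi$ is nonequivariantly trivial, and so $X\simeq S^n\times S^m$.

Let $\sE$ be the local system on $(U_j)_{hG}$ formed by the chains on the fibres of $S(\eta\oplus\eta)$. It is the fibre of $e(\eta)^2\colon\Z\to\Z[2k]$. We fix a homotopy from $e(\eta)$ to the pullback of $\mu$. This identifies $\sE$ with the pullback of $E$, and so gives an equivalence
\begin{equation}\label{eq:product}
C(X)\simeq C(Y)\otimes E .
\end{equation}
In particular, $G$ acts trivially on $H_*(X)$. By Lemma~\ref{lem:fibre}(3), $X/G$ is finitely dominated with vanishing finiteness obstruction. Its universal cover satisfies Poincar\'e duality, so it is homotopy equivalent to a finite oriented Poincar\'e complex of even dimension $d$.
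\end{cons}

\subsection{The normal map}\label{sec:normal}

\begin{cons}[The equivariant fundamental class]\label{cons:spivak}
Let $\tau=\V+\xi-\R^2$, a virtual $G$--bundle on $X$. The transfers of the two sphere bundles compose to a map
\[
\rho\colon\mathbb{S}\simeq\Sigma^\infty B_+\longrightarrow Y^{\R-\V}\longrightarrow X^{-\tau}
\]
of spectra with $G$--action. This is a composition of Spivak data in the sense of \cite[\S3.3]{HKK24}.

Let $b\in B$ be fixed by a subgroup $S$. Smoothing $\xi$ over the linear sphere $Y_b$ makes the fibre $X_b$ a closed smooth free $S$--manifold. It is diffeomorphic to $S^n\times S^m$, and its stable tangent bundle is $\tau|_{X_b}$. The inclusion $X_b\to X$ is an $S$--homotopy equivalence. By naturality of transfers, it identifies the restriction of $\rho$ to $S$ with the Pontryagin--Thom class of $X_b$. In particular, $\rho$ exhibits $X^{-\tau}$ as the dual of $\Sigma^\infty X_+$.
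\end{cons}

\begin{cons}\label{cons:normal}
For each prime $p$ dividing $|G|$, let $S_p\leq G$ be the preimage of a Sylow $p$--subgroup of $G/Z$. By Smith theory it fixes a point $b_p\in B$. Choose integers $a_p$ with $\sum_pa_p[G:S_p]=1$. Let $\Omega$ be the $G$--set with $|a_p|$ orbits $G/S_p$ for each $p$. Let $\epsilon\colon\Omega\to\{\pm1\}$ record the sign of $a_p$, so that $\sum_{i\in\Omega}\epsilon_i=1$. Note that $Z$ acts trivially on $\Omega$.

Let $M$ be the corresponding disjoint union of copies of $G\times_{S_p}X_{b_p}$. It is a closed smooth free $G$--manifold, and $M\to X$ is $G$--homotopy equivalent to the projection $\Omega\times X\to X$. The pullback of $\tau$ is the stable tangent bundle of $M$. On the components where $\epsilon=-1$, we alter this identification by a reflection in a trivial summand. The result is a degree one normal map
\[
f\colon M/G\longrightarrow X/G .
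\]
\end{cons}

\begin{prop}\label{prop:cover}
If the surgery obstruction of $f$ vanishes in $L^h_d(\Z G)$, then $G$ acts freely, smoothly and homologically trivially on $S^n\times S^m$.
\end{prop}

\begin{proof}
Surgery gives a closed smooth manifold $N$ and a homotopy equivalence $N\to X/G$ normally cobordant to $f$. Forgetting the action, $\widetilde N\to X$ is normally cobordant to $M\to X$. The latter is a union of fibre inclusions $X_b\to X$ with signs adding up to $1$. As $B$ is connected, it is normally cobordant to a single fibre inclusion, which is a homotopy equivalence. Since $L_{d+1}(\Z)=0$, the manifold $\widetilde N$ is $h$--cobordant, and hence diffeomorphic, to $X_b\cong S^n\times S^m$.
\end{proof}

\subsection{The quadratic kernel}\label{sec:kernel}

\begin{nota}\label{nota:W}
Let $\omega=\sum_i\epsilon_i\,i\in\Z[\Omega]$ and $\Lambda=\Z[\Omega]/\Z\omega$. Consider the finite $\Gamma$--set
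\[
W=\{(i,i')\in\Omega^2\mid i\neq i'\}\ \sqcup\ \big(\epsilon^{-1}(-1)\times C_2\big),
\]
on which $s$ acts freely. It maps to $\Omega^2$, the second summand by the diagonal. Let $[W]\in\Z[W]^\Gamma$ have coefficient $\epsilon_i\epsilon_{i'}$ at $(i,i')$ and coefficient $1$ on the second summand. Its image in $\Z[\Omega]^{\otimes2}$ is $\omega\otimes\omega-\sum_i\epsilon_i\,i\otimes i$. Since $\sum_i\epsilon_i=1$, its image in $\Lambda^{\otimes2}$ is a duality.

For a $G$--space $A$, the diagonal of $A$ induces a $\Gamma$--map
\[
\delta_A\colon C(A\times W)\longrightarrow C(A\times\Omega)^{\otimes2}\longrightarrow(C(A)\otimes\Lambda)^{\otimes2}.
\]
Since $\Gamma$ acts freely on $X\times W$, we have a class
\[
[X]\otimes[W]\in\pi_dC(X\times W)^{h\Gamma}\cong\pi_dC(X\times W)_{h\Gamma}.
\]
We write $\psi_X$ for its image under $\delta_X$.
\end{nota}

\begin{prop}\label{prop:kernel}
Up to sign, the surgery obstruction of $f$ is the class of $(C(X)\otimes\Lambda,\psi_X)$.
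\end{prop}

\begin{proof}
We use the description of the quadratic kernel in \cite[II, \S\S1--4]{Ran80}. A stable map $\alpha\colon\Sigma^\infty A_+\to\Sigma^\infty A'_+$ of free $G$--spaces has a quadratic construction $\psi_\alpha\colon H_*(A/G)\to\pi_*(C(A')^{\otimes2})_{h\Gamma}$, which satisfies
\begin{equation}\label{eq:composition}
\psi_{\alpha\beta}=\psi_\alpha\beta_*+\alpha_*^{\otimes2}\psi_\beta .
\end{equation}
The kernel is the cofibre of the Umkehr map on chains. Its structure is the image of the quadratic construction of the stable Umkehr map, evaluated on $[X/G]$.

The stable Umkehr map is dual to $M^{-\tau}\to X^{-\tau}$. First dualise using $\rho$ on $X$. By Construction~\ref{cons:spivak}, the Pontryagin--Thom class of $M\simeq\Omega\times X$ is $\epsilon_i\rho$ on the component $i$, equivariantly for its stabiliser. The dual map is therefore $\alpha=\epsilon\circ\mathrm{tr}$, where $\mathrm{tr}$ is the transfer of the covering $\Omega\times X\to X$.

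The duality on $X$ defined by $f$ differs from that defined by $\rho$ by a self--equivalence $\beta$ of $\Sigma^\infty X_+$. This has degree one because $f$ does. Thus the stable Umkehr map is $\alpha\beta$, and the kernel is $\cofib(\alpha_*)=C(X)\otimes\Lambda$. The second term of \eqref{eq:composition} vanishes in this cofibre, so it suffices to compute $\psi_\alpha[X/G]$.

The transfer is the collapse map of a fibrewise embedding of the covering into a trivial vector bundle. By the double point theorem \cite{CR17}, applied fibrewise, $\psi_{\mathrm{tr}}[X/G]$ is the fundamental class of the double point space $(X\times\{i\neq i'\})/\Gamma$, up to an overall sign convention. Applying $\epsilon_*^{\otimes 2}$ gives the first summand of $[W]$. With the same convention, the sum formula for $1+(-1)=0$ shows that $\psi_{-1}$ is the diagonal followed by the projection to homotopy $C_2$--orbits. By \eqref{eq:composition}, this contributes the second summand of $[W]$.
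\end{proof}

\section{Vanishing of the obstruction}\label{sec:vanishing}

In \S\ref{sec:halving} we give a condition under which half of a sphere provides a nullcobordism. It applies to the base sphere in the central case, which we settle in \S\ref{sec:central}. In the gap case it applies to the fibre sphere, but only after the algebraic surgery of \S\ref{sec:separation}. We finish the argument in \S\ref{sec:fibre}.

\subsection{Halving a sphere}\label{sec:halving}

\begin{cons}\label{cons:halving}
Let $\zeta$ be a complex $G$--vector bundle of real rank $l>0$. The complement of $S(\zeta\oplus0)$ in $S(\zeta\oplus\zeta)$ is the total space of the pullback of $\zeta$ to $S(0\oplus\zeta)$. This gives a fibrewise cofibre sequence
\[
S(\zeta)_+\longrightarrow S(\zeta\oplus\zeta)_+\xrightarrow{\ g\ }S(\zeta)_+\wedge S^\zeta .
\]
The diagonal of the last term factors $\Gamma$--equivariantly as
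\begin{equation}\label{eq:diagonal}
S(\zeta)_+\wedge S^\zeta\longrightarrow S(\zeta)_+\wedge S^\zeta\wedge S^{\zeta\otimes\sigma}\longrightarrow(S(\zeta)_+\wedge S^\zeta)^{\wedge2}.
\end{equation}
The first map is a zero section, so on chains it is the cap product with $e(\zeta\otimes\sigma)$.

Now let $A$ be a $\Gamma$--space mapping to the base of $\zeta$, and suppose that
\begin{equation}\label{eq:euler}
e(\zeta\otimes\sigma)=e(\zeta)\quad\text{in }H^l(A_{h\Gamma}).
\end{equation}
The tautological section trivialises $e(\zeta)$ over $S(\zeta)$. A homotopy witnessing \eqref{eq:euler} thus gives a trivialisation $h$ of $e(\zeta\otimes\sigma)$ over $(S(\zeta)|_A)_{h\Gamma}$. In turn, $h$ gives a nullhomotopy of the map of local systems on $A_{h\Gamma}$ induced by \eqref{eq:diagonal}.
\end{cons}

\begin{lem}\label{lem:halving}
Restrict to a point of $A$ and forget the actions. Then $g$ and $h$ satisfy the duality condition for a nullcobordism of the diagonal class of $S^{2l-1}$.
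\end{lem}

\begin{proof}
Over a point, the homotopy witnessing \eqref{eq:euler} is unique because $H^{l-1}(\mathrm{pt})=0$. So $h$ is given by the tautological section.

We must identify the resulting lift of $(g\wedge1)\circ\mathrm{diag}$ along the inclusion of $S(\zeta\oplus0)$ into the second factor. Write the points of the complement of $S(\zeta\oplus0)$ as $(x,v)$ with $x\in S^{l-1}$ and $v\in\R^l$. Up to a shear and a sign, the nullhomotopy keeps the first copy of $(x,v)$ fixed and moves the second along the ray $(x,v+\lambda x)$, $\lambda\geq 0$. This ray ends at the point $x$ of $S(\zeta\oplus0)$. The lift is therefore $(x,v)\mapsto((x,v),x)$. It sends the fundamental class to the $l$--fold suspension of the diagonal class of $S^{l-1}$, which is a duality.
\end{proof}

\subsection{The central case}\label{sec:central}

\begin{prop}\label{prop:central}
In the central case, the surgery obstruction of $f$ vanishes for every choice of $j$ and $(\eta,\mu)$.
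\end{prop}

\begin{proof}
We first check \eqref{eq:euler} for $\zeta=\V_0$ and $A=B\times W$. Since $s$ acts freely on $W$, each stabiliser of a point of $W$ is the graph of a homomorphism $w\colon S\to C_2$ with $S\leq G$. Since $z$ acts trivially on $W$, we have $z\in\ker w$. The space $A_{h\Gamma}$ is a union of the corresponding spaces $BS$, so it suffices to check \eqref{eq:euler} on the Sylow subgroups of each $S$. On those of odd order, $w$ is trivial. A Sylow $2$--subgroup fixes a point of $B$, and so $\V_0$ comes from a representation whose character vanishes outside $\langle z\rangle$. Tensoring with $w$ does not change this representation. This proves \eqref{eq:euler}.

Let $X_0\subset X$ be the part lying over $S(0\oplus\V_0)$, and let $l$ be the real rank of $\V_0$. Collapsing the part over $S(\V_0\oplus0)$ maps $X$ to the Thom space of $\V_0$ over $X_0$. This induces a map
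\[
g\colon C(X)\otimes\Lambda\longrightarrow L=C(X_0)[l]\otimes\Lambda .
\]
As in \eqref{eq:diagonal}, the composite $g^{\otimes2}\delta_X$ factors through the cap product with $e(\V_0\otimes\sigma)$ on $C(X_0\times W)[l]$. The pullback of $h$ to $X_0\times W$ gives a $\Gamma$--equivariant nullhomotopy of this map, and hence a nullhomotopy of $g_*\psi_X$.

Nonequivariantly, $B$ is contractible and $\xi$ is trivial. The underlying data are thus those of Lemma~\ref{lem:halving}, tensored with the dualities on $C(S^m)$ and $\Lambda$. So we have a nullcobordism. Finally, $L\simeq C(S(\V_0))[l]\otimes\Lambda\otimes E$ is perfect with trivial class in $\widetilde K_0(\Z G)$ by Lemma~\ref{lem:fibre}(3).
\end{proof}

\subsection{Isotropy separation for quadratic structures}\label{sec:separation}

In this subsection we assume the gap case. Nothing here depends on the fibre sphere.

\begin{cons}\label{cons:H}
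Consider the finite $\Gamma$--complexes
\[
A_j=U_j\times S(\R[G]^{\oplus j}\otimes\sigma),\qquad A_j^0=A_j\times S(\sigma^{\oplus2j}).
\]
The isotropy groups of $A_j$ meet $C_2$ trivially and project to members of $\F$. Those of $A_j^0$ are themselves members of $\F$. For $N\in\D(\Z\Gamma)$ we put
\[
\sH(N)=\colim_j\,(N\otimes C(A_j))^{h\Gamma},\qquad \sH^0(N)=\colim_j\,(N\otimes C(A^0_j))^{h\Gamma}.
\]
Let $c\in H^2(C_2)$ be the Euler class of $\sigma^{\oplus2}$, so that $2c=0$. Since $C(S(\sigma^{\oplus2j}))=\fib(c^j)$, the cofibre of $\sH^0(N)\to\sH(N)$ is $\sH(N)[c^{-1}]$. For $K\in\D(\Z G)$, we define $\Q(K)=\sH(K^{\otimes2})$ and $\sL(K)=\Q(K)[c^{-1}]$. Thus there is a fibre sequence
\begin{equation}\label{eq:separation}
\sH^0(K^{\otimes2})\longrightarrow\Q(K)\longrightarrow\sL(K).
\end{equation}
\end{cons}

\begin{lem}\label{lem:Q}
\begin{enumerate}
\item The functor $\Q$ is quadratic, and its cross effect on $\sC$ is $(K\otimes K')^{hG}$.
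\item The functor $\sL$ is exact on $\D(\Z G)$, and its homotopy groups are killed by $2$.
\item If $T$ is perfect, then $\sH^0(T^{\otimes2})\simeq(T^{\otimes2})_{h\Gamma}$.
\end{enumerate}
\end{lem}

\begin{proof}
For (1), $\sH$ is exact, so $\Q$ is quadratic with cross effect $\colim_j(K\otimes K'\otimes C(A_j))^{hG}$. The union of the $A_j$ is $S$--equivariantly contractible for each $S\in\F$. Hence the map from this colimit to $(K\otimes K')^{hG}$ is an equivalence when $K$ is induced from a member of $\F$, and so for all $K\in\sC$.

For (2), a cofibre sequence $K_1\to K\to K_2$ gives a filtration of $K^{\otimes2}$ with quotients $K_1^{\otimes2}$, $\ind_G^\Gamma(K_1\otimes K_2)$ and $K_2^{\otimes2}$. The class $c$ acts as zero on the middle one, which proves exactness. The second claim holds because $2c=0$.

For (3), the complex $T^{\otimes2}\otimes C(A_j^0)$ is nilpotent over $\Gamma$. We may thus replace homotopy fixed points by homotopy orbits, and the union of the $A_j^0$ is contractible.
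\end{proof}

\begin{cons}
Put $K=C(Y)\otimes\Lambda\in\sC$. Every stabiliser of a point of $W$ fixes a nonzero vector of $\R[G]\otimes\sigma$. So our map $Y\to U_{j_0}$ is covered by a $\Gamma$--map $Y\times W\to A_{j_0}$. Its graph carries $[Y]\otimes[W]\in\pi_nC(Y\times W)^{h\Gamma}$ to a class in $\pi_n\sH(C(Y\times W))$. We let
\[
\psi_Y\in\pi_n\Q(K)
\]
be the image of this class under $\delta_Y$. It is Poincar\'e, because its underlying class is the tensor product of the dualities on $C(S^n)$ and $\Lambda$.
\end{cons}

The next result is our analogue of the gluing class. It says that the image of $\psi_Y$ in $\sL(K)$ is carried by the fixed sets of the involutions.

\begin{prop}[Localisation of the double point class]\label{prop:localisation}
There is a map $u\colon F\to K$ from a perfect complex such that:
\begin{enumerate}
\item the image of $\psi_Y$ in $\pi_n\sL(K)$ lifts to $\pi_n\sL(F)$;
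\item for $T=F^\vee[n]$, the complex $T^{\otimes2}$ has homology only in degrees at least $n+2$.
\end{enumerate}
\end{prop}

\begin{proof}
We may take $Y$ to be a finite--dimensional $G$--CW complex with isotropy in $\F$. Each isotropy group has at most one involution, so the fixed sets $Y^t$ of the involutions $t\in G$ are disjoint. Put
\[
\Sigma=\coprod_t(Y\times W)^{ts}=\coprod_tY^t\times\{(i,ti)\mid ti\neq i\},\qquad
\Phi=\coprod_tY^t\times(\Omega\setminus\Omega^t)\subset Y\times\Omega .
\]

Let $S\leq\Gamma$ be the stabiliser of a point of $(Y\times W)\setminus\Sigma$. It is isomorphic to a member of $\F$, and its subgroup of prime order, if any, lies in $G$. As noted in the proof of Lemma~\ref{lem:fibre}, this implies that $c$ is nilpotent in $H^*(S)$. Since $Y$ is finite--dimensional, $c$ acts nilpotently on $C(Y\times W,\Sigma)$. Hence
\[
\sH(C(\Sigma))[c^{-1}]\xrightarrow{\ \simeq\ }\sH(C(Y\times W))[c^{-1}].
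\]
The map $Y\times W\to(Y\times\Omega)^2$ sends $\Sigma$ into $\Phi\times\Phi$. So the image of $\psi_Y$ in $\pi_n\sL(K)$ lifts to $\pi_n\sL(C(\Phi))$. By Lemma~\ref{lem:Q}(2), it lifts further to $\pi_n\sL(F)$, where $F$ is the fibre of multiplication by $2$ on $C(\Phi)$. This gives (1).

The group $G$ acts freely on $\Phi$. Indeed, the stabiliser of $(y,i)$ with $y\in Y^t$ is a subgroup of the $2$--group $G_y$ which misses its only involution $t$. Thus $F$ is nilpotent.

Let $n_t+1$ be the real rank of the subbundle of $\V|_{B^t}$ fixed by $t$. By Smith theory, $B^t$ is $\mathbb{F}_2$--acyclic, so $Y^t$ has the $\mathbb{F}_2$--homology of $S^{n_t}$. Hence $H_*(F)=H_{*+1}(\Phi;\mathbb{F}_2)$ is finite, and $F$ is perfect. Moreover, $T$ has homology only in degrees at least $n-\max_tn_t$. The hypothesis $\chi(t)<0$ says that $2(n_t+1)<n+1$. Therefore $2(n-n_t)\geq n+2$, which gives (2).
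\end{proof}

\begin{prop}\label{prop:surgery}
There is a Poincar\'e cobordism $K\to\overline K\leftarrow K'$ in $(\sC,\Q)$ from $\psi_Y$ to a structure $\psi'$ which lifts to $\pi_n\sH^0(K'^{\otimes2})$.
\end{prop}

\begin{proof}
We perform algebraic surgery on $u$, with the notation of Recollections~\ref{rec:surgery}. The spectrum of maps from $F$ to $T$ is $(T^{\otimes2})_{hG}[-n]$. By Proposition~\ref{prop:localisation}(2), its $\pi_0$ and $\pi_1$ vanish. So $gu$ has a nullhomotopy, unique up to homotopy. Thus $\overline g\colon\overline K\to T$ is determined before we choose $h$.

By Proposition~\ref{prop:localisation}(1) and the exactness of $\sL$, the image $\overline v$ of $\psi_Y$ in $\sL(\overline K)$ has a nullhomotopy $\kappa$. Then $\overline g_*\kappa$ is a nullhomotopy of the image of $g_*\psi_Y$ in $\sL(T)$. By \eqref{eq:separation} and Lemma~\ref{lem:Q}(3), the obstruction to lifting it to a nullhomotopy $h$ of $g_*\psi_Y$ lies in $\pi_n(T^{\otimes2})_{h\Gamma}$. This group is zero, so we may choose such an $h$.

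Let $(K',\psi')$ be the result of the surgery. The image of $\psi'$ in $\sL(K')\simeq\fib(\sL(\overline K)\to\sL(T))$ is the pair $(\overline v,\overline g_*\kappa)$, and $\kappa$ is a nullhomotopy of this pair. Hence $\psi'$ lifts along \eqref{eq:separation}.
\end{proof}

\subsection{Multiplication with the fibre}\label{sec:fibre}

We remain in the gap case, and now make the choices left open in Construction~\ref{cons:X}. The cobordism of Proposition~\ref{prop:surgery} is a class in
\[
\pi_{n+1}\sH\big(\cofib(K^{\otimes2}\oplus K'^{\otimes2}\to\overline K{}^{\otimes2})\big)
\]
with boundary $(\psi_Y,-\psi')$. Choose $j\geq j_0$ so large that this class, the formula for its boundary, and the lift of $\psi'$ all exist at the $j$th stage of the colimits in Construction~\ref{cons:H}.

Then choose $(\eta,\mu)$ as in Lemma~\ref{lem:fibre}. Some multiple of the canonical line bundle over $S(\sigma^{\oplus2j})/C_2$ is trivial. So after replacing $\eta$ by any sufficiently divisible multiple, we have
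\begin{equation}\label{eq:choice}
\eta\otimes\sigma\cong\eta\ \text{ over }A_j^0\qquad\text{and}\qquad k>\dim A_j^0+1 .
\end{equation}

\begin{cons}
Let $\widehat A$ be the pullback of $S(\eta\oplus\eta)$ to $A_j$. It is a finite--dimensional free $\Gamma$--space. The fundamental class and the diagonal of the fibres give maps of local systems $\Z[m]\to\sE\to\sE^{\otimes2}\simeq E^{\otimes2}$ on $(A_j)_{h\Gamma}$. They induce $\Gamma$--maps
\[
C(A_j)[m]\longrightarrow C(\widehat A)\longrightarrow E^{\otimes2}\otimes C(A_j)\longrightarrow E^{\otimes2}.
\]
Inverting the norm, we obtain a transformation, natural in $N\in\D(\Z\Gamma)$,
\[
I\colon(N\otimes C(A_j))^{h\Gamma}[m]\longrightarrow(N\otimes C(\widehat A))^{h\Gamma}\simeq(N\otimes C(\widehat A))_{h\Gamma}\longrightarrow(N\otimes E^{\otimes2})_{h\Gamma}.
\]
\end{cons}

\begin{lem}\label{lem:I}
The quadratic complexes $(C(X)\otimes\Lambda,\psi_X)$ and $(K'\otimes E,I\psi')$ have the same class in $L^h_d(\Z G)$.
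\end{lem}

\begin{proof}
We first show that $I\psi_Y=\psi_X$ under \eqref{eq:product}. The pullback of $\widehat A$ to $Y\times W$ is $X\times W$, and the fibrewise fundamental class sends $[Y]\otimes[W]$ to $[X]\otimes[W]$. The diagonal of $X$ is the fibrewise diagonal followed by the diagonal of $Y$. On chains it is therefore the composite
\[
C(X)\longrightarrow C(Y)\otimes E^{\otimes2}\longrightarrow C(Y)^{\otimes2}\otimes E^{\otimes2}.
\]
The claim now follows from the naturality of the norm for the map $X\times W\to\widehat A$.

Next we apply $I$ to the cobordism. The homology of $E^{\otimes2}$ lies in degrees $0$, $m$ and $2m$, and $m>\dim A_j$. So the map $C(A_j)[m]\to E^{\otimes2}$ is nonequivariantly the augmentation followed by the diagonal class of $S^m$. On underlying classes, $I$ thus takes the tensor product with this duality. Hence $K\otimes E\to\overline K\otimes E\leftarrow K'\otimes E$ is a quadratic Poincar\'e cobordism. By Lemma~\ref{lem:fibre}(3), all three complexes are perfect with trivial class in $\widetilde K_0(\Z G)$.
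\end{proof}

\begin{prop}\label{prop:gap}
In the gap case, the surgery obstruction of $f$ vanishes for these choices of $j$ and $(\eta,\mu)$.
\end{prop}

\begin{proof}
By Proposition~\ref{prop:kernel} and Lemma~\ref{lem:I}, we need a nullcobordism of $(K'\otimes E,I\psi')$. By \eqref{eq:choice}, Construction~\ref{cons:halving} applies to $\zeta=\eta$ and $A=A_j^0$. On fibrewise chains, its collapse map is the canonical map $\fib(e(\eta)^2)\to\fib(e(\eta))[k]$. The homotopy fixed in Construction~\ref{cons:X} identifies this with the pullback of the canonical map $g\colon E\to E'$. We thus obtain a $\Gamma$--equivariant nullhomotopy of the composite
\begin{equation}\label{eq:null}
C(A_j^0)[m]\longrightarrow E^{\otimes2}\otimes C(A_j^0)\xrightarrow{\ g^{\otimes2}\otimes1\ }E'^{\otimes2}\otimes C(A_j^0).
\end{equation}

The isotropy groups of $A_j^0$ lie in $\F$, and $E$ and $E'$ are perfect over each of them. Hence the last two terms of \eqref{eq:null} are nilpotent over $\Gamma$. By naturality of the norm, $I\psi'$ may then be computed as follows. Start with the lift of $\psi'$ to $(K'^{\otimes2}\otimes C(A_j^0))^{h\Gamma}$ and apply the first map of \eqref{eq:null}. Then invert the norm and apply the augmentation of $C(A_j^0)$. The nullhomotopy of \eqref{eq:null} therefore gives a nullhomotopy of the image of $I\psi'$ in $((K'\otimes E')^{\otimes2})_{h\Gamma}$.

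It remains to check the duality condition. After the augmentation, the nullhomotopy amounts to a map $C(A_j^0)[2k]\to\cofib(g^{\otimes2})$. The target has no homology in degrees strictly between $2k$ and $3k-1$. By \eqref{eq:choice}, this map is thus determined nonequivariantly by its restriction to a point. So the underlying data are those of Lemma~\ref{lem:halving}, tensored with the duality on $K'$, and $K'\otimes E\to K'\otimes E'$ is a nullcobordism. By Lemma~\ref{lem:fibre}(3), its target is perfect with trivial class in $\widetilde K_0(\Z G)$.
\end{proof}

We can now prove the main result. By Proposition~\ref{prop:admissible}, it implies Theorems~\ref{thmA} and~\ref{thmC}.

\begin{thm}\label{thm:main}
Let $G$ be a finite group with an admissible character. Then there is an odd $n$ such that, for infinitely many odd $m$, the group $G$ acts freely, smoothly and homologically trivially on $S^n\times S^m$.
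\end{thm}

\begin{proof}
The surgery obstruction of $f$ vanishes by Proposition~\ref{prop:central} or Proposition~\ref{prop:gap}, so Proposition~\ref{prop:cover} gives the action. In either case we may replace $\eta$ by any multiple without changing $Y$. This gives infinitely many $m$ for the same $n$.
\end{proof}

\end{document}
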